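\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\hh}{{\mathbb H}}
\newcommand{\aaa}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Dd}{{\mathscr D}}
\newcommand{\Oo}{{\mathscr O}}
\newcommand{\Ll}{{\mathscr L}}
\newcommand{\Rr}{{\mathscr R}}
\newcommand{\Vv}{{\mathscr V}}
\newcommand{\Mm}{{\mathscr M}}
\newcommand{\HH}{{\bf H}}
\newcommand{\bxi}{\overline{\xi}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\im}{{\rm im}}
\newcommand{\can}{{\rm can}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\DR}{{\rm DR}}
\newcommand{\CC}{{\rm CC}}
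\newcommand{\MHM}{{\rm MHM}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Res}{{\rm Res}}

\begin{document}

\title[The Hodge filtration on a regular holonomic module]{The nonabelian Hodge filtration on a regular holonomic $\Dd$-module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every regular holonomic $\Dd$-module on a smooth complex variety has a good filtration whose
associated graded is a successive extension of associated gradeds of pure complex Hodge modules. This extends
Simpson's degeneration of flat bundles to systems of Hodge bundles, to arbitrary perverse sheaves. It follows that
every regular holonomic module has a Cohen--Macaulay filtration satisfying Kodaira--Saito vanishing, and that its
characteristic cycle is that of a Hodge module. The proof approximates a logarithmic $\lambda$-connection to any
order in $\lambda$ by variations of mixed Hodge structure, and uses a weak form of strictness valid for
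morphisms of $\Dd$-modules which do not respect the Hodge structures.
\end{abstract}

\maketitle

\section{Introduction}

Recall that the {\em nonabelian Hodge filtration} on the moduli space of flat bundles over a smooth projective
variety $X$ is the $\Gm$-equivariant family of moduli spaces of $\lambda$-connections over $\aaa^1$
\cite{hodgefilt}. Each $\Gm$-orbit has a limit at $\lambda=0$. For an individual flat bundle, this says that there
is a Griffiths transverse filtration whose associated graded Higgs bundle is semistable
\cite{iterated} \cite{Langer14} \cite{LSZ}. The stable factors of this Higgs bundle come from variations of Hodge
structure. So an arbitrary flat bundle has a filtration which, after passing to the associated graded, looks like
the Hodge filtration of a variation.

In \cite{perf}, Simpson extended the family of $\lambda$-connections to complexes of $\Dd_X$-modules which are
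perfect over $\Oo_X$. This class is stable under direct image by smooth projective morphisms, and he suggested
that the resulting moduli stacks should be governed locally by mixed Hodge or twistor modules. See \cite{KTY}
for recent work on the associated twistor stack. As soon as one allows morphisms with singular fibers, the natural
objects are no longer $\Oo$-perfect. They are regular holonomic $\Dd$-modules, or equivalently perverse sheaves.
Saito's theory \cite{MHP} \cite{MHM} gives a Hodge filtration on those which underlie Hodge modules, but these are
very special. The purpose of this paper is to construct a nonabelian Hodge filtration on all of them.

Say that a good filtration $F$ on a $\Dd_X$-module $M$ is {\em quasi-Hodge} if the graded sheaf $\gr^FM$ on $T^*X$
is a successive extension of sheaves $\gr^FS_i$, where the $S_i$ are polarizable pure complex Hodge modules. For a
flat bundle on a projective variety these are exactly the filtrations recalled above. The condition replaces the one
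imposed over $\lambda=0$ in \cite{perf}, which asks for semistability, local freeness and vanishing Chern classes.

Our main result, Theorem \ref{main}, is the following:
\begin{quote}
{\em Every regular holonomic $\Dd$-module on a smooth complex algebraic variety has a quasi-Hodge filtration.}
\end{quote}
There is no hypothesis on the singularities or the local monodromy, and the module need not be semisimple.

The theorem transfers to arbitrary perverse sheaves any property of the associated graded of a Hodge module which is
stable under extensions. In \S\ref{applications} we obtain the following for every regular holonomic $M$.
\newline
---There is a good filtration for which $\gr^FM$ is Cohen--Macaulay.
\newline
---When $X$ is projective, this filtration satisfies the Kodaira--Saito vanishing theorem. When $X$ is an abelian
variety, its terms satisfy generic vanishing.
\newline
---There is a direct sum $N$ of pure Hodge modules with the same characteristic cycle as $M$, whose projective direct
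images dominate those of $M$ in every cohomological degree.

Global good filtrations on holonomic modules were constructed by Kashiwara and Kawai in the regular case \cite{KK} and
by Malgrange in general \cite{Malgrange}. It is classical that one can choose the filtration so that $\gr^FM$ has no
embedded components \cite{Bjork}. The Cohen--Macaulay property is much stronger. It is what is needed for duality to
work in the filtered category, and Saito proved it for Hodge modules. Bressler, Saito and Youssin showed that it makes
the filtered de Rham complex {\em filtered perverse} \cite{BSY}. We have not found its existence for a general
regular holonomic module in the literature, even locally.

There are two earlier extensions of Saito's vanishing theorem through nonabelian Hodge theory. Arapura
\cite{Arapura} treats semistable nilpotent logarithmic Higgs bundles with vanishing Chern classes. Wei \cite{Wei} treats
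the twistor $\Dd$-modules of Sabbah and Mochizuki \cite{Sabbah} \cite{Mochizuki07}. A twistor structure exists on every
simple regular holonomic module. However it is not $\Gm$-equivariant in general, and its fiber at $\lambda=0$ need not have
conic support. It therefore does not give a filtration on the module.

For a logarithmic connection on a normal crossings pair, the filtration we want comes from the work of Simpson,
Langer and Mochizuki. The difficulty is to get from there to a simple module with arbitrary singularities. Such a module
is the image of a morphism $j_!V\rightarrow j_*V$. The source and target inherit quasi-Hodge filtrations, but the
morphism is not strict, since its rank can drop at $\lambda=0$. The associated graded of the image then depends on
higher order terms in $\lambda$. Semistability does not directly control these terms, because the sheaves $\gr^FS$
for different simple Hodge modules can have nonzero morphisms between them which are not isomorphisms.

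We proceed in two steps. In \S\ref{logarithmic} we show that modulo any power $\lambda^k$, the Rees module of $V$ is both a
quotient and a submodule of Rees modules of variations of {\em mixed} Hodge structure. The idea of building these by
universal extensions is that of Hain's relative completion \cite{Hain}, and of the variations attached to
deformation spaces by Eyssidieux and Simpson \cite{ES}. Modulo $\lambda^k$, our morphism is then replaced by a filtered
morphism between mixed Hodge modules. It is usually not a morphism of Hodge modules, so Saito's strictness theorem
doesn't apply. The other step, done first in \S\ref{special}, is a substitute for strictness which holds for all such
morphisms. Its proof adapts Chevalley's device of describing a line by a tensor equation.

Our filtration depends on choices, and we don't treat irregular singularities. These limitations are discussed at the end.

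\section{Quasi-Hodge filtrations}

\subsection{The Rees construction}

All varieties are separated and defined over $\cc$. We use algebraic right $\Dd$-modules, a flat bundle $V$ on $U$
standing for $\omega_U\otimes V$. Regularity includes regularity at infinity. Decreasing filtrations are made increasing by
$F_p=F^{-p}$. For a filtered object $M$ put
$$
\xi(M):=\bigoplus_pF_pM\cdot\lambda^p,\qquad \xi_k(M):=\xi(M)/\lambda^k\xi(M).
$$
Thus $\xi_1(M)=\gr^FM$. Let $R_X:=\xi(\Dd_X)$. A $\Dd_X$-module with good filtration is the same thing as a coherent
graded $R_X$-module without $\lambda$-torsion. The $\Dd_X$-module is recovered by setting $\lambda=1$.

Morphisms between graded objects are always homogeneous, of some degree. All of the classes of objects we consider
are stable under shifting the grading, and we suppress the shifts from the notation.

\subsection{Complex Hodge modules}
\label{complexhm}

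Let $X$ be smooth. Denote by $\MHM(X)$ the category of real algebraic mixed Hodge modules \cite{MHM} provided with an action
of $\cc$. The underlying filtered $\Dd_X$-module of such an object is by definition the summand on which the two actions
of $\cc$ agree. When $X$ is a point we get complex mixed Hodge structures. Only quasi-unipotent objects will be needed, so
everything takes place within Saito's original theory. We use the following standard facts.

\smallskip\noindent
(M1) The category $\MHM(X)$ is abelian, and its objects have finite length. The underlying $\Dd_X$-module functor is exact
and faithful. The functor $\xi$ is exact, hence so is each $\xi_k$. For a mixed Hodge structure $H$, the module $\xi(H)$ is
free over $\cc[\lambda]$ and $\xi(H\otimes N)=\xi(H)\otimes_{\cc[\lambda]}\xi(N)$.

\smallskip\noindent
(M2) A simple object is pure and polarizable, and its underlying $\Dd_X$-module is simple. The last assertion follows from
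the semisimplicity theorem for complex variations of Hodge structure \cite{Deligne87}.

\smallskip\noindent
(M3) For $N,N'\in\MHM(X)$, the vector space $\Hom_{\Dd_X}(N,N')$ has a natural mixed Hodge structure $\HH(N,N')$. Morphisms
$H\otimes N\rightarrow N'$ in $\MHM(X)$ correspond to morphisms of mixed Hodge structures $H\rightarrow\HH(N,N')$.
In particular, evaluation and composition respect the Hodge structures.

\subsection{The definition}

\begin{definition}
\label{defqh}
A graded $R_X$-module is {\em of Hodge type} if it has a finite filtration by graded submodules whose successive quotients
are of the form $\gr^FS$ for simple objects $S\in\MHM(X)$. A good filtration on a $\Dd_X$-module $M$ is {\em quasi-Hodge} if
$\gr^FM$ is of Hodge type.
\end{definition}

These notions are stable under shifts, by Tate twisting, and under restriction to open subsets.

\begin{lemma}
\label{extensions}
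Suppose $0\rightarrow M'\rightarrow M\rightarrow M''\rightarrow 0$ is an exact sequence of coherent $\Dd_X$-modules.
If $M'$ and $M''$ have quasi-Hodge filtrations, then so does $M$.
\end{lemma}
\begin{proof}
The filtration of $M''$ is generated by finitely many terms $F_pM''$. Lift each of them to a coherent $\Oo_X$-submodule of
$M$ mapping onto it. These generate a filtration whose image is $F_{\cdot}M''$. Add a shift of $F_{\cdot}M'$ to make it
exhaustive, obtaining a good filtration $G$ of $M$. Since $G\cap M'$ is good, there is $c$ with
$G_p\cap M'\subset F_{p+c}M'$ for all $p$. Then $F_pM:=G_p+F_{p+c}M'$ is a good filtration which induces the given
filtration on $M''$ and a shift of the given one on $M'$. Hence $\gr^FM$ is an extension of modules of Hodge type.
\end{proof}

\section{A substitute for strictness}
\label{special}

\subsection{Special morphisms}

Fix $k\geq 1$. For $N,N'\in\MHM(X)$, evaluation gives
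$$
\xi_k\HH(N,N')\otimes_{\cc[\lambda]}\xi_k(N)\rightarrow\xi_k(N').
$$
Thus a homogeneous element $u\in\xi_k\HH(N,N')$ defines a morphism $\xi_k(N)\rightarrow\xi_k(N')$, again denoted $u$.
We call these morphisms {\em special}. They include the powers of $\lambda$ and the morphisms induced from $\MHM(X)$. By
(M3) they are stable under composition, and under linear combinations in a given degree. If $v_1$ and $v_2$ are special with
the same source, then $(v_1,v_2)$ is special after a Tate twist of one of the targets. So an intersection of two kernels of
special morphisms is again such a kernel.

\subsection{Kernels and images}

\begin{theorem}
\label{weakstrict}
Suppose $u:\xi_k(N)\rightarrow\xi_k(N')$ is special. Then
\newline
(1)\, $\ker(u)$ is of Hodge type; and
\newline
(2)\, $\im(u)$ is the kernel of a special morphism $\xi_k(N')\rightarrow\xi_k(N'')$, for some $N''\in\MHM(X)$.
\end{theorem}
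\begin{proof}
Use induction on the length of $N$, with $N'$ arbitrary. If $N=0$ the image is the kernel of the identity. Otherwise choose a
simple subobject $S\subset N$ and put $H:=\HH(S,N')$. By (M2) and Schur's lemma the evaluation map is injective, so we regard
$H\otimes S$ as a subobject of $N'$. Let $u_S\in\xi_k(H)$ be the restriction of $u$.

The main point is to construct a special morphism $c:\xi_k(N')\rightarrow\xi_k(N^\sharp)$ such that
\begin{equation}
\label{propc}
c\circ u_S=0\ \mbox{ in }\ \xi_k\HH(S,N^\sharp),\qquad \ker(c)=u(\xi_k(S)).
\end{equation}
If $u_S=0$ take the identity. If not, write $u_S=\lambda^ah$ where $0\leq a<k$ and $h=h_1$ is the first element of a
homogeneous basis $h_1,\ldots,h_m$ of $\xi(H)$. Let $\Sigma\subset H\otimes H$ be the sub-Hodge structure of symmetric
tensors. Using the inclusions
$$
\Sigma\otimes S\subset H\otimes H\otimes S\subset H\otimes N',
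$$
define the mixed Hodge module $N_1:=(H\otimes N')/(\Sigma\otimes S)$. The projection onto $N_1$ corresponds to a morphism
$H\rightarrow\HH(N',N_1)$. The image of $h$ is therefore a special morphism
$$
c_1:\xi_k(N')\rightarrow\xi_k(N_1),\qquad x\mapsto[h\otimes x].
$$
The composition $H\otimes H\rightarrow\HH(N',N_1)\otimes\HH(S,N')\rightarrow\HH(S,N_1)$ vanishes on $\Sigma$, and
$h\otimes h\in\xi(\Sigma)$. Hence $c_1\circ h=0$ in $\xi_k\HH(S,N_1)$.

Conversely suppose $c_1(x)=0$, that is $h\otimes x\in\xi_k(\Sigma\otimes S)$. Contracting the first factor with the linear
form dual to $h$ shows that $x\in\xi_k(H\otimes S)$. Write $x=\sum h_i\otimes s_i$ with $s_i\in\xi_k(S)$. The symmetry of
$\sum h_1\otimes h_i\otimes s_i$ forces $s_i=0$ for $i>1$. Thus
$$
\ker(c_1)=h\otimes\xi_k(S)\cong\xi_k(S).
$$
Now put $c:=(c_1,\lambda^{k-a})$, with $N^\sharp:=N_1\oplus N'$. Then $c\circ u_S=(\lambda^ac_1\circ h,\lambda^kh)=0$.
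The kernel of $\lambda^{k-a}$ on $\xi_k(S)$ is $\lambda^a\xi_k(S)$, so $\ker(c)=\lambda^ah\otimes\xi_k(S)$.
This proves \eqref{propc}.

The sequence of mixed Hodge structures
$$
0\rightarrow\HH(N/S,N^\sharp)\rightarrow\HH(N,N^\sharp)\rightarrow\HH(S,N^\sharp)
$$
is exact, and remains so after applying $\xi_k$. By the first part of \eqref{propc}, $c\circ u$ is induced by a special morphism
$\overline{u}:\xi_k(N/S)\rightarrow\xi_k(N^\sharp)$. The inductive hypothesis applies to $\overline u$.

By the second part of \eqref{propc}, if $cu(x)=0$ then $x$ can be modified by a section of $\xi_k(S)$ so that $u(x)=0$.
We get an exact sequence
$$
0\rightarrow\ker(u_S)\rightarrow\ker(u)\rightarrow\ker(\overline{u})\rightarrow 0.
$$
The module $\ker(u_S)$ is either $\xi_k(S)$ or $\lambda^{k-a}\xi_k(S)$. In both cases it is a successive extension of
copies of $\gr^FS$. This gives (1).

Finally, $\im(u)$ contains $\ker(c)$, so $\im(u)=c^{-1}(\im(\overline u))$. If $\im(\overline u)=\ker(v)$ with $v$
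special, then $\im(u)=\ker(v\circ c)$. This gives (2).
\end{proof}

\begin{corollary}
\label{socle}
If $u$ is special, then the kernel of multiplication by $\lambda$ on $\im(u)$ is of Hodge type.
\end{corollary}
\begin{proof}
Write $\im(u)=\ker(v)$ with $v$ special. The module in question is the kernel of the special morphism $(v,\lambda)$.
\end{proof}

\section{Logarithmic $\lambda$-connections}
\label{logarithmic}

In this section $Y$ is a connected smooth projective variety of dimension $n\geq1$ with a fixed polarization, $D=\bigcup D_i$ is
a simple normal crossings divisor, and $U:=Y-D$. Let $\Rr$ be the Rees algebra of the sheaf of logarithmic differential
operators. A {\em logarithmic $\lambda$-connection} will mean a graded left $\Rr$-module coherent over $\Oo_Y[\lambda]$.
Those which are killed by $\lambda$ are the systems of logarithmic Hodge sheaves. Tensor products and duals are taken over
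$\Oo_Y[\lambda]$.

\subsection{Variations of Hodge structure}
\label{variations}

By a {\em variation} we mean a graded-polarizable admissible variation of complex mixed Hodge structure on $U$ with
unipotent local monodromy. These are the same as the smooth objects of $\MHM(U)$ with such monodromy
\cite[Theorem 3.27]{MHM}. For a variation $P$, let $\bxi(P)$ be the Rees module of its canonical extension to $Y$, and
$\bxi_k(P):=\bxi(P)/\lambda^k$. We need three results from the literature.

\smallskip\noindent
(V1) The logarithmic $\lambda$-connection $\bxi(P)$ is locally free over $\Oo_Y[\lambda]$. The functor $\bxi$ is exact and
commutes with tensor products and duals \cite{Schmid} \cite{Kashiwara}.

\smallskip\noindent
(V2) The modules $\bxi_1(W)$, for $W$ a simple variation, are exactly the slope-stable locally free systems of logarithmic
Hodge sheaves with vanishing rational Chern classes. This is the correspondence of Simpson and Mochizuki for the trivial
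parabolic structure \cite{Simpson90} \cite[Theorem 1.4 and Chapter 10]{Mochizuki06}.

\smallskip
For the third, suppose $f:Y\rightarrow X$ is a morphism to a smooth proper variety and put $j:=f|_U$. For a logarithmic
$\lambda$-connection $T$ define complexes of graded right $R_X$-modules
$$
\Phi_*(T):={\bf R}f_*\big(\Omega_Y^{\cdot}(\log D)\otimes T\otimes f^*R_X\big)[n],\qquad \Phi_!(T):=\Phi_*(T(-D)).
$$
Here we take the de Rham complex of the tensor product $\lambda$-connection. The inclusion $T(-D)\rightarrow T$ gives a natural
map $\can:\Phi_!\rightarrow\Phi_*$. Since $f^*R_X$ is locally free over $\Oo_Y[\lambda]$, both functors take short exact
sequences to triangles. Since $f$ is proper, their cohomology modules are coherent over $R_X$.

\smallskip\noindent
(V3) For a variation $P$ there are natural isomorphisms
$$
H^i\Phi_!(\bxi(P))\cong\xi(H^ij_!P),\qquad H^i\Phi_*(\bxi(P))\cong\xi(H^ij_*P),
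$$
under which $\can$ corresponds to the natural morphism of Hodge modules. This is Saito's logarithmic comparison theorem
together with strictness of the direct image \cite[Proposition 3.11 and Theorem 2.14]{MHM}.

\smallskip
When $X$ is a point, (V3) is the degeneration of the Hodge to de Rham spectral sequence. It has the following consequence.
We denote by $\Ext_{\Rr}$ the direct sum of the graded $\Ext$ groups over all shifts.

\begin{lemma}
\label{ext}
For variations $P$ and $Q$ there are natural isomorphisms
$$
\Ext^i_{\Rr}(\bxi(P),\bxi_k(Q))\cong\xi_kH^i(U,P^\vee\otimes Q).
$$
\end{lemma}
\begin{proof}
By (V1) and the Spencer resolution, the left side is the hypercohomology of the logarithmic de Rham complex of
$\bxi_k(P^\vee\otimes Q)$. By (V3) the corresponding hypercohomology for $\bxi(P^\vee\otimes Q)$ is
$\xi H^i(U,P^\vee\otimes Q)$. These modules have no $\lambda$-torsion, so the long exact sequence for multiplication by
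$\lambda^k$ gives the result.
\end{proof}

\subsection{Approximation by mixed variations}

Let $\Ll$ be the category of logarithmic $\lambda$-connections having a finite filtration whose quotients are of the form
$\bxi_1(W)$ for simple variations $W$. It contains $\bxi_k(P)$ for every variation $P$.

\begin{lemma}
\label{abelian}
The kernel and cokernel of a morphism between objects of $\Ll$ are again in $\Ll$.
\end{lemma}
\begin{proof}
A nonzero morphism between stable Higgs bundles of degree zero is generically an isomorphism. Its determinant is then a nonzero
section of a line bundle of degree zero, so it is an isomorphism everywhere. By (V2), any morphism between two of the
$\bxi_1(W)$ is therefore zero or invertible. The successive extensions of such a family of objects form an exact abelian
subcategory, by the usual induction on length \cite[1.2]{Ringel}.
\end{proof}

\begin{proposition}
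\label{cover}
Every $T\in\Ll$ is a quotient of $\bxi(P)$ for some variation $P$.
\end{proposition}
\begin{proof}
By induction on the length of the filtration, we may assume given an exact sequence
$$
0\rightarrow\bxi_1(W)\rightarrow T\rightarrow T'\rightarrow 0
$$
and a surjection $\bxi(P')\rightarrow T'$. The obstruction to lifting it to $T$ lies in
$\Ext^1_{\Rr}(\bxi(P'),\bxi_1(W))$. By Lemma \ref{ext} this group is $\xi_1(H)$, where $H:=H^1(U,P'^\vee\otimes W)$.

The identity of $H$ is a Hodge class in $H^1(U,P'^\vee\otimes W\otimes H^\vee)$. The groups $\Ext^2$ vanish in the
category of mixed Hodge structures, so this class comes from an extension in $\MHM(U)$
$$
0\rightarrow H^\vee\otimes W\rightarrow P''\rightarrow P'\rightarrow 0.
$$
The middle term is smooth with unipotent local monodromy, so it is a variation. Every extension of local systems of $P'$ by $W$ is
a pushout of this one, hence splits after pullback to $P''$. In other words the morphism
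$H\rightarrow H^1(U,P''^\vee\otimes W)$ is zero.

By naturality in Lemma \ref{ext}, the obstruction vanishes after pullback to $P''$. The surjection
$\bxi(P'')\rightarrow T'$ therefore lifts to $T$. Together with $\bxi(W)\rightarrow\bxi_1(W)$, the lift gives a surjection
$\bxi(P''\oplus W)\rightarrow T$.
\end{proof}

Call a logarithmic $\lambda$-connection $E$ an {\em $\Ll$-lattice} if it is locally free over $\Oo_Y[\lambda]$ and
$E/\lambda E\in\Ll$. Then $E_k:=E/\lambda^kE$ belongs to $\Ll$ for all $k$. The dual of an $\Ll$-lattice is again one.

\begin{corollary}
\label{sandwich}
Suppose $E$ is an $\Ll$-lattice and $k\geq 1$. There are variations $P$ and $Q$, a surjection
$a:\bxi_k(P)\rightarrow E_k$ and an injection $b:E_k\rightarrow\bxi_k(Q)$.
\end{corollary}
\begin{proof}
Proposition \ref{cover} gives $a$. Apply the same proposition to $(E^\vee)_k$, and dualize the resulting surjection of locally free
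$\Oo_Y[\lambda]/\lambda^k$-modules to get $b$.
\end{proof}

\subsection{Direct images of lattices}
\label{directimages}

Assume now that $j:U\rightarrow X$ is affine and quasi-finite. Then $j_!$ and $j_*$ are exact on holonomic modules and on Hodge
modules. Write $\Phi$ for either $\Phi_!$ or $\Phi_*$.

\begin{lemma}
\label{exactphi}
For $T\in\Ll$ the complex $\Phi(T)$ has cohomology only in degree $0$, so $\Phi$ is an exact functor on $\Ll$. For a
variation $P$,
$$
\Phi_!(\bxi_k(P))=\xi_k(j_!P),\qquad\Phi_*(\bxi_k(P))=\xi_k(j_*P).
$$
If $E$ is an $\Ll$-lattice, then $\Phi(E)$ is a coherent module in degree $0$ without $\lambda$-torsion, and
$\Phi(E)/\lambda^k=\Phi(E_k)$.
\end{lemma}
\begin{proof}
The displayed formulas follow from (V3). Taking $k=1$ and using induction on length gives the first assertion. For the last,
consider the exact sequence
$$
H^{i-1}\Phi(E_1)\rightarrow H^i\Phi(E)\stackrel{\lambda}{\rightarrow}H^i\Phi(E)\rightarrow H^i\Phi(E_1).
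$$
For $i\neq0$ it shows that $\lambda$ is surjective on $H^i\Phi(E)$. The grading is bounded below, so this module is zero. For
$i=0$ it shows that $\lambda$ is injective. The formula for $\Phi(E_k)$ follows.
\end{proof}

We also need to identify the fibers at $\lambda=1$. The following is standard, compare \cite[Appendix A]{EV}.

\begin{lemma}
\label{atone}
Suppose $E$ is an $\Ll$-lattice, and let $\Vv:=E/(\lambda-1)E$ and $V:=\Vv|_U$. Assume that no eigenvalue of a residue of $\Vv$,
and no difference of two eigenvalues of the same residue, is a nonzero integer. Then setting $\lambda=1$ in
$\can:\Phi_!(E)\rightarrow\Phi_*(E)$ gives the natural morphism $j_!V\rightarrow j_*V$.
\end{lemma}
\begin{proof}
Let $\iota:U\rightarrow Y$ be the inclusion. It suffices to see that the complexes
$\Omega^{\cdot}_Y(\log D)\otimes\Vv\otimes\Dd_Y[n]$ and $\Omega^{\cdot}_Y(\log D)\otimes\Vv(-D)\otimes\Dd_Y[n]$
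resolve $\iota_*V$ and $\iota_!V$ respectively, since we can then apply the direct image by $f$.

This can be checked locally in the analytic topology. There $\Vv$ has a frame in which the connection is
$d+\sum A_i\,dx_i/x_i$ with constant commuting matrices $A_i$ \cite{Deligne70}. It is thus a successive extension of external
products of rank one connections in one variable. For the connection $d+\alpha\,dx/x$, the complex resolves
$\Dd/(x\partial_x+\alpha)\Dd$. This module is the $*$-extension when $\alpha\notin\zz_{>0}$ and the $!$-extension when
$\alpha\notin\zz_{\leq0}$. The first condition holds for the eigenvalues $\alpha$ of $\Vv$, and the second for the eigenvalues
$\alpha+1$ of $\Vv(-D)$.
\end{proof}

\section{Degeneration of a regular connection}

Fix a $\qq$-vector subspace $K\subset\cc$ such that $\cc=\qq\oplus K$. We will move all residue eigenvalues into $K$.
This avoids parabolic structures, and ensures that only unipotent variations occur in the limit.

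\subsection{Normalizing the residues}

\begin{lemma}
\label{kummer}
Suppose $X$ is smooth and proper, $U_0\subset X$ is a connected smooth locally closed subvariety, and $V_0$ is a flat bundle
on $U_0$ with regular singularities. After replacing $U_0$ by an affine open subset, there exist
\newline
(1)\, a pair $(Y,D)$ as in \S\ref{logarithmic}, with an action of a finite group $G$;
\newline
(2)\, a $G$-invariant morphism $f:Y\rightarrow X$ inducing an \'etale Galois covering $p:U\rightarrow U_0$ with group $G$; and
\newline
(3)\, a $G$-equivariant extension of $V:=p^*V_0$ to a vector bundle $\Vv$ on $Y$ with logarithmic connection, all of whose residue
eigenvalues lie in $K$.
\end{lemma}
\begin{proof}
We may assume $U_0$ affine. Choose a smooth projective normal crossings compactification $(Y_0,D_0)$ mapping to $X$, and a
logarithmic extension of $V_0$. Its residue eigenvalues lie in $\frac1m\zz+K$ for some $m\geq1$.

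Choose finitely many rational functions such that each component of $D_0$ is defined, near each of its points, by one of them.
Adjoining their $m$-th roots to $\cc(U_0)$ gives a Galois extension, with group $G$. Shrink $U_0$ so that its normalization $U$ in
this extension is \'etale over it. By equivariant resolution, $U$ has a $G$-equivariant smooth projective compactification
$Y$ with simple normal crossings boundary, dominating $Y_0$.

The pullback of each component of $D_0$ has all multiplicities divisible by $m$. A residue of the pulled back connection is
a combination of commuting residues on $Y_0$, with these multiplicities as coefficients. Its eigenvalues therefore lie in
$\zz+K$. The space $K$ injects into $\cc/\zz$, so we can choose a set of representatives for $\cc/\zz$ containing $K$. Let
$\Vv$ be the corresponding Deligne extension \cite[II.5.4]{Deligne70}. Its eigenvalues lie in $K$, and it is
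$G$-equivariant by uniqueness.
\end{proof}

\begin{lemma}
\label{chern}
Suppose $\Vv$ is a vector bundle with logarithmic connection on $(Y,D)$ whose residue eigenvalues lie in $K$. Then its rational
Chern classes vanish, and it is slope-semistable as a connection.
\end{lemma}
\begin{proof}
Let $\iota_i:D_i\rightarrow Y$ be the inclusions, and let $\Vv_{i,\alpha}\subset\Vv|_{D_i}$ be the generalized eigenbundles of
$\Res_i$. The Atiyah class of $\Vv$ is $-\sum\iota_{i*}(\Res_i)$ \cite[Appendix B]{EV}. Multiply by its $(r-1)$-st power, take
the trace, and use the projection formula. This gives, for $r\geq1$,
\begin{equation}
\label{chernformula}
r\,\ch_r(\Vv)=-\sum_{i,\alpha}\alpha\cdot\iota_{i*}\ch_{r-1}(\Vv_{i,\alpha})
\end{equation}
in $H^r(Y,\Omega^r_Y)\subset H^{2r}(Y,\cc)$. The nilpotent part of $\Res_i$ contributes nothing. Indeed, pull back to a smooth
modification of $D_i$ on which the kernels of its powers extend to subbundles. Then the Atiyah class preserves this flag and the
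nilpotent part lowers it, so the trace is zero; and pullback is injective on Hodge cohomology.

The left side of \eqref{chernformula} lies in $H^{2r}(Y,\qq)$ and the right side lies in $K\otimes_\qq H^{2r}(Y,\qq)$.
Since $\qq\cap K=0$, both are zero.

If $\Vv'\subset\Vv$ is a saturated subsheaf preserved by the connection, then the line bundle $\det\Vv'$ inherits a logarithmic
connection. Its residues are sums of elements of $K$. The same argument gives $c_1(\Vv')=0$, which proves semistability.
\end{proof}

\subsection{Simpson's filtration}

We use two results of Langer.

\smallskip\noindent
(L1) A slope-semistable logarithmic connection has a finite Griffiths transverse filtration whose associated graded is a
torsion-free slope-semistable system of logarithmic Hodge sheaves \cite[Theorem 5.5]{Langer14}. This extends Simpson's
construction on curves \cite{iterated}; see also \cite{LSZ}.

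\smallskip\noindent
(L2) A torsion-free slope-semistable logarithmic Higgs sheaf with vanishing rational Chern classes is locally free. If it is
filtered by Higgs subsheaves with torsion-free semistable quotients of degree zero, then these quotients are locally free with
vanishing rational Chern classes \cite[Theorems 2.1 and 2.2]{Langer22}.

\smallskip
Statement (L2) is trivial on a curve. In higher dimensions Langer states it in characteristic $p$, for liftable pairs and ranks at
most $p$. The statement over $\cc$ follows by spreading out: semistability is open, Chern classes are compatible with
specialization, and in a flat projective family local freeness on one fiber implies it on the generic fiber.

\begin{proposition}
\label{lattice}
A logarithmic connection $\Vv$ as in Lemma \ref{chern} has a finite Griffiths transverse filtration whose Rees module is an
$\Ll$-lattice.
\end{proposition}
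\begin{proof}
Take the filtration given by (L1). Its associated graded $A$ has the same Chern classes as $\Vv$, so it is locally free by (L2).
The Rees module is therefore locally free over $\Oo_Y[\lambda]$.

Choose a Jordan--H\"older filtration of $A$ by saturated graded Higgs subsheaves. The quotients have degree zero and are stable with
respect to graded subsheaves. They are then stable as Higgs sheaves, because any Higgs subsheaf of a graded object has a graded
limit of the same rank and degree. By (L2) they are locally free with vanishing Chern classes. By (V2) they have the form
$\bxi_1(W)$, so $A\in\Ll$.
\end{proof}

\section{The existence theorem}

\subsection{Statement and proof}

\begin{theorem}
\label{main}
Suppose $X$ is a smooth complex algebraic variety and $M$ is a regular holonomic $\Dd_X$-module. Then $M$ has a quasi-Hodge
filtration.
\end{theorem}
\begin{proof}
Extending $M$ to a smooth compactification, we may assume $X$ proper. By Lemma \ref{extensions} we may assume $M$ simple. If its
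support is a point then it underlies a Hodge module, so suppose otherwise. Then $M$ is the image of
$j_{0!}V_0\rightarrow j_{0*}V_0$, where $j_0:U_0\rightarrow X$ is the inclusion of a smooth affine locally closed subvariety and
$V_0$ is a flat bundle with regular singularities \cite[\S3.4]{HTT}. We are free to shrink $U_0$.

Apply Lemma \ref{kummer}. The morphism $j=j_0\circ p$ is affine and quasi-finite, so we are in the situation of
\S\ref{directimages}. The flat bundle $V_0$ is the $G$-invariant summand of $p_*V$. Hence $M$ is the image of
\begin{equation}
\label{average}
\frac1{|G|}\sum_{g\in G}\can\circ g:\ j_!V\rightarrow j_*V.
\end{equation}

{\em Step 1: lifting to Rees modules.}
Let $E$ be the $\Ll$-lattice given by Proposition \ref{lattice}. The filtration of $\Vv$ is finite, so there is an integer $e$ such
that all of the isomorphisms $g^*\Vv\cong\Vv$ send $F_i$ into $F_{i+e}$. They give morphisms $\rho_g:g^*E\rightarrow E$ of
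degree $e$. Since $f\circ g=f$, there are also isomorphisms $\gamma_g:\Phi_!(T)\cong\Phi_!(g^*T)$, natural in $T$. Put
$$
L_!:=\Phi_!(E),\qquad L_*:=\Phi_*(E),\qquad
\varphi:=\frac1{|G|}\sum_{g\in G}\can\circ\Phi_!(\rho_g)\circ\gamma_g:\ L_!\rightarrow L_*.
$$
By Lemmas \ref{exactphi} and \ref{atone}, $L_!$ and $L_*$ are the Rees modules of good filtrations on $j_!V$ and $j_*V$.
At $\lambda=1$ the morphism $\varphi$ becomes \eqref{average}.

Give $M\subset j_*V$ the induced filtration. Then $\xi(M)$ is the saturation of $I:=\varphi(L_!)$ in $L_*$ with respect to
$\lambda$. We will show that this filtration is quasi-Hodge.

{\em Step 2: reduction to a finite order in $\lambda$.}
The module $\xi(M)/I$ is coherent and $\lambda$-torsion. Choose $k\geq1$ such that it is killed by $\lambda^{k-1}$. As $\xi(M)$
is saturated, we get
$$
I\cap\lambda^{k-1}L_*=\lambda^{k-1}\xi(M).
$$
Let $\varphi_k:\Phi_!(E_k)\rightarrow\Phi_*(E_k)$ be the reduction of $\varphi$ modulo $\lambda^k$. Its image is
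$(I+\lambda^kL_*)/\lambda^kL_*$. The kernel of $\lambda$ on $L_*/\lambda^kL_*$ is $\lambda^{k-1}L_*/\lambda^kL_*$. Therefore
\begin{equation}
\label{grM}
\ker\big(\lambda\,|\,\im(\varphi_k)\big)=\big(\lambda^{k-1}\xi(M)+\lambda^kL_*\big)/\lambda^kL_*\cong\gr^FM.
\end{equation}

{\em Step 3: replacing $\varphi_k$ by a special morphism.}
Choose $a:\bxi_k(P)\rightarrow E_k$ and $b:E_k\rightarrow\bxi_k(Q)$ as in Corollary \ref{sandwich}. By Lemma \ref{abelian}, the
kernel of $a$ and the cokernel of $b$ lie in $\Ll$. By Lemma \ref{exactphi}, $\Phi_!(a)$ is therefore surjective and $\Phi_*(b)$ is
injective. So the composition
$$
u:=\Phi_*(b)\circ\varphi_k\circ\Phi_!(a):\ \xi_k(j_!P)\rightarrow\xi_k(j_*Q)
$$
has image isomorphic to $\im(\varphi_k)$.

We claim that $u$ is special. By naturality of $\gamma_g$ and $\can$, it is the average of the morphisms
$$
\can\circ\Phi_!(w_g)\circ\gamma_g,\qquad w_g:=b\circ\rho_g\circ g^*(a):\ \bxi_k(g^*P)\rightarrow\bxi_k(Q),
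$$
which all have the same degree. Here $\gamma_g$ is induced by the isomorphism of Hodge modules $j_!P\cong j_!g^*P$, so it is special.
Put $H_g:=H^0(U,g^*P^\vee\otimes Q)$. By Lemma \ref{ext} with $i=0$, the morphism $w_g$ is given by an element of $\xi_k(H_g)$,
acting through the evaluation morphism of variations $H_g\otimes g^*P\rightarrow Q$. This evaluation induces morphisms of Hodge modules
$$
H_g\otimes j_!g^*P\rightarrow j_!Q\rightarrow j_*Q,
$$
hence by (M3) a morphism $H_g\rightarrow\HH(j_!g^*P,j_*Q)$. By (V3) and the $\cc[\lambda]$-linearity of $\Phi_!$, the composition
$\can\circ\Phi_!(w_g)$ is the special morphism defined by the image of $w_g$. This proves the claim.

Corollary \ref{socle} now says that the kernel of $\lambda$ on $\im(u)$ is of Hodge type. By \eqref{grM} this kernel is
isomorphic to $\gr^FM$.
\end{proof}

\section{Applications}
\label{applications}

Let $M$ be a regular holonomic $\Dd_X$-module and $d:=\dim X$. Choose a quasi-Hodge filtration. Let $S_1,\ldots,S_r$ be
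the simple Hodge modules occurring in a filtration of $\gr^FM$ as in Definition \ref{defqh}, and put $N:=\bigoplus S_i$.

\subsection{Cohen--Macaulay filtrations}

\begin{theorem}
\label{cm}
Every nonzero regular holonomic $\Dd_X$-module has a good filtration whose associated graded is a Cohen--Macaulay sheaf of dimension $d$
on $T^*X$.
\end{theorem}
\begin{proof}
Each $\gr^FS_i$ is Cohen--Macaulay of dimension $d$ \cite[Lemme 5.1.13]{MHP}. Equivalently, its sheaves
${\mathscr E}xt^q(-,\Oo_{T^*X})$ vanish for $q\neq d$. This condition is stable under extensions.
\end{proof}

By the Riemann--Hilbert correspondence and \cite{BSY}, it follows that every algebraically constructible perverse sheaf of complex vector spaces on
$X$ underlies a filtered perverse complex.

\subsection{Vanishing theorems}

Write $\DR(M)$ for the de Rham complex, placed in degrees $-d,\ldots,0$, with its induced filtration.

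\begin{theorem}
\label{vanishing}
Suppose $X$ is projective and $A$ is an ample line bundle. For any quasi-Hodge filtration and all $p$,
$$
\hh^i(X,\gr_p^F\DR(M)\otimes A)=0\ \ (i>0),\qquad \hh^i(X,\gr_p^F\DR(M)\otimes A^{-1})=0\ \ (i<0).
$$
If $X$ is an abelian variety, each $F_pM$ is a GV-sheaf: for every $i$, the set of $B\in{\rm Pic}^0(X)$ with
$H^i(X,F_pM\otimes B)\neq0$ has codimension at least $i$.
\end{theorem}
\begin{proof}
The complex $\gr^F_p\DR(M)$ depends only on the graded module $\gr^FM$, and this dependence is exact. So it is a successive extension
of the complexes $\gr^F_p\DR(S_i)$, to which Saito's theorem \cite[Proposition 2.33]{MHM} applies. On an abelian variety the sheaves
$\gr^F_pS_i$ are GV by \cite{PS} \cite{PPS}, and the GV condition is stable under extensions.
\end{proof}

The choice of filtration matters here even for flat bundles on a curve. If $V$ has a quotient line bundle of negative degree, as for
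an oper, then $H^1(\omega_X\otimes V\otimes A)\neq0$ when $A$ is the inverse of that quotient. The trivial filtration of $V$ does not
satisfy the theorem.

\begin{corollary}
Suppose $X$ is projective, $A$ is ample and $M\neq0$. Let $M_0$ be the first nonzero term of a quasi-Hodge filtration. Then
$H^i(X,M_0\otimes A)=0$ for $i>0$, and $H^0(X,M_0\otimes A^m)\neq0$ for some $1\leq m\leq d+1$. If $A$ is also globally generated, then
so is $M_0\otimes A^{d+1}$.
\end{corollary}
\begin{proof}
The first nonzero complex $\gr^F_p\DR(M)$ is $M_0$ placed in degree $0$, which gives the vanishing. For $m\geq1$ the dimension of
$H^0(X,M_0\otimes A^m)$ is then a nonzero polynomial in $m$ of degree at most $d$. The last assertion is Castelnuovo--Mumford regularity.
\end{proof}

\subsection{Comparison with the limit}

The Rees module of $M$ degenerates it to $\gr^FM$. This in turn degenerates to $\gr^FN$, which is the special fiber of the Rees
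module of $N$. Thus $M$ is joined to a Hodge module by a chain of flat families of $\lambda$-connections, in analogy with the ubiquity of
variations of Hodge structure \cite{Simpson92}. Write $\CC$ for the characteristic cycle, and $g_+$ for the direct image of
$\Dd$-modules.

\begin{theorem}
\label{cycles}
We have $\CC(M)=\CC(N)$. For every projective morphism $g:X\rightarrow X'$ to a smooth variety and every $i$,
$$
\CC(H^ig_+M)\leq\CC(H^ig_+N).
$$
In particular, the characteristic cycles of perverse sheaves of complex vector spaces on $X$ are exactly those of direct sums of pure
complex Hodge modules.
\end{theorem}
\begin{proof}
The equality follows from additivity of the support cycle. For the inequality, let $C$ be the direct image of the $R_X$-module
$\xi(M)$. The module $H^i(C)/\lambda$ surjects onto the associated graded of a good filtration of $H^ig_+M$. It also injects into
$H^i$ of the direct image of $\gr^FM$. The latter complex is a successive extension of the direct images of the $\gr^FS_l$, whose
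cohomology modules are $\gr^FH^ig_+S_l$ by strictness \cite[Theorem 2.14]{MHM}. All of these sheaves have support of dimension at most
$\dim X'$, and we can compare their cycles in that dimension.
\end{proof}

\subsection{Remaining questions}

The limit $N$ is not canonical. For example, let $M$ be the simple module generated by $x^\alpha$ on $\aaa^1$, with
$\alpha\notin\qq$. The filtration generated by $x^\alpha$ has associated graded $\cc[x,\eta]/(x\eta)$. This is an extension of the
associated gradeds of the constant module and the delta module. It is also the associated graded of the simple Hodge module generated by
$x^{1/2}$. A canonical limit should come from using the real parts of the residue eigenvalues as parabolic weights, in place of our
splitting $\cc=\qq\oplus K$.

Theorem \ref{main} gives a quasi-Hodge filtration on each cohomology module of a direct image $g_+M$. We have not shown that the
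filtration induced from $M$ is quasi-Hodge. That would be the full analogue of the compatibility with smooth direct images in
\cite{perf}, and would seem to require a version of Theorem \ref{weakstrict} for complexes.

Finally, regularity is used in an essential way in Lemma \ref{ext}, which says that the relevant deformations are controlled by
logarithmic de Rham cohomology. We do not know whether Theorem \ref{main}, or even Theorem \ref{cm}, holds for irregular holonomic modules.

\end{document}
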